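\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{algorithm}
\usepackage{algpseudocode}

\algnewcommand\Input{\item[\textbf{Input:}]}
\algnewcommand\Output{\item[\textbf{Output:}]}

\newcommand{\dproblem}[3]{%
\begin{center}
\begin{tabular}{@{}l p{0.74\textwidth}@{}}
\multicolumn{2}{@{}l}{\textbf{#1}}\\
Input: & #2\\
Problem: & #3
\end{tabular}
\end{center}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Hbar}{\overline{\mathbf{H}}}
\newcommand{\triv}{\mathbf{1}}
\newcommand{\FO}{\textnormal{FO}}
\newcommand{\FOp}{\textnormal{FO}[{\equiv}]}
\newcommand{\FOq}{\textnormal{FO+MOD}}
\newcommand{\sep}{\textnormal{SEP}}
\newcommand{\pspace}{\textnormal{PSPACE}}
\newcommand{\exptime}{\textnormal{EXPTIME}}
\newcommand{\expspace}{\textnormal{EXPSPACE}}
\DeclareMathOperator{\rk}{rk}

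\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{clr}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{prm}[thm]{Problem}

\title[First-order separation and temporal interpolation]{The complexity of first-order separation and temporal interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L_1,L_2$ be regular languages given by nondeterministic automata. The first-order separation problem asks whether some first-order definable language contains $L_1$ and is disjoint from $L_2$. It is known to be \pspace-hard and to lie in \exptime. We show that it is \pspace-complete, for finite and for infinite words. On finite words the same holds with modular predicates or with modular quantifiers. Recognizing the aperiodic pointlike sets of a finite semigroup is \pspace-complete as well. Finally we prove that deciding whether two formulas of linear temporal logic have a Craig interpolant is \expspace-complete.
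\end{abstract}

\maketitle

\section{Introduction}

A standard way to study a logic is to ask which languages it can tell apart. For first-order logic (\FO) on words, with the order of positions and letter predicates, the starting point is the theorem of Sch\"utzenberger, McNaughton and Papert. It says that a language is \FO-definable iff it is recognized by a finite \emph{aperiodic} semigroup, that is, one with only trivial subgroups (see \cite{DG}). Cho and Huynh \cite{CH} proved that testing this for the language of a deterministic automaton is \pspace-complete.

This paper is about the following more general problem for a class of languages $\mathcal C$.
\dproblem{SEP($\mathcal C$)}{nondeterministic finite automata for languages $L_1,L_2$}{Is there $K\in\mathcal C$ with $L_1\subseteq K$ and $K\cap L_2=\emptyset$?}
For example, $(aa)^+$ and $a(aa)^*$ are disjoint but have no first-order separator. A language is in $\mathcal C$ iff it can be separated from its complement. So $\sep(\FO)$ is \pspace-hard.

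Decidability of $\sep(\FO)$ follows from Henckell's description of aperiodic pointlike sets \cite{He} together with an observation of Almeida \cite{Al}. Place and Zeitoun \cite{PZ1} gave a new proof and extended the result to infinite words. These algorithms compute a fixed point among the subsets of a recognizing semigroup. They take time exponential in the size of that semigroup, hence doubly exponential in the size of the automata. These are the bounds stated in the recent survey \cite{KWZ}. A reduction from automata to semigroups in \cite{PZ2} saves one exponential. To our knowledge the remaining gap between \pspace{} and \exptime{} has been open, even when the input is a multiplication table. We close it.

\begin{thm}\label{thm:fo}
$\sep(\FO)$ is \pspace-complete. So is its analogue for languages of infinite words given by nondeterministic B\"uchi automata.
\end{thm}

Our algorithm covers other classes too. Let $\HH$ be a \emph{variety of finite groups}, that is, a class closed under subgroups, quotients and finite direct products. Write $\Hbar$ for the class of finite semigroups all of whose subgroups are in $\HH$, and also for the class of languages they recognize. Van Gool and Steinberg \cite{GS} showed that $\sep(\Hbar)$ is decidable whenever $\HH$ is. We call $\HH$ \emph{easy} if membership in $\HH$ can be decided in polylogarithmic space from the multiplication table of a group. The varieties of trivial, abelian, nilpotent and solvable groups and of $p$-groups are all easy.

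Let $\FOp$ be first-order logic with the additional predicates $x\equiv r\pmod d$ on positions. Let $\FOq$ be first-order logic with modular counting quantifiers. Pointlike sets are defined in Section~\ref{sec:finite}.

\begin{thm}\label{thm:more}\leavevmode
\begin{enumerate}
\item\label{it:H} For every easy variety $\HH$, the problem $\sep(\Hbar)$ is in \pspace. So is deciding whether a subset of a semigroup, given by its multiplication table, is $\Hbar$-pointlike.
\item\label{it:pl} Deciding whether a subset of a semigroup, given by its multiplication table, is aperiodic pointlike is \pspace-complete.
\item\label{it:mod} $\sep(\FOp)$ and $\sep(\FOq)$ are \pspace-complete.
\end{enumerate}
\end{thm}

In these two theorems our contribution is the upper bounds. The lower bounds come from \cite{CH,KRSZ,PZ2}.

Separation is closely related to interpolation in linear temporal logic (LTL). A valid implication of LTL need not have a Craig interpolant, which leads to the next problem.
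\dproblem{LTL INTERPOLANT EXISTENCE}{LTL formulas $\varphi,\psi$}{Is there an LTL formula $\chi$, using only variables common to $\varphi$ and $\psi$, such that $\varphi\to\chi$ and $\chi\to\psi$ are valid?}
Kurucz, Wolter and Zakharyaschev \cite{KWZ} derive its decidability from that of $\sep(\FO)$. With the algorithms above this gives doubly exponential time at best. The lower bound inherited from validity is \pspace. We improve both.

\begin{thm}\label{thm:ltl}
LTL interpolant existence is \expspace-complete, over finite words and over infinite words.
\end{thm}

We use a search argument from the work of Bulatov, Kozik, Mayr and Steindl on subpower membership \cite{BKMS}. They search an exponentially large semigroup in polynomial space by multiplying in one generator at a time and applying Savitch's theorem \cite[Theorem~2.1]{BKMS}; see also Kozen \cite{Ko}. For the transformations of two points they alternate group computations with recursive calls, each of which loses a coordinate \cite[Theorem~2.3]{BKMS}. Our algorithm has a similar recursive shape. Separation becomes a membership problem for a semigroup of binary relations with one additional operation, the union of a subgroup. In general, additional operations can make subpower membership \exptime-complete \cite{Kz}. Ours does have to be applied in several rounds.

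\begin{exm}
On $\{1,2,3,4\}$ consider the permutation $a=(1\,2)(3\,4)$ and the relation $b=\{(1,3),(4,1)\}$. A product with two factors $b$ contains at most one pair. So $\{a,a^2\}$ is the only nontrivial subgroup of $\gen{a,b}$. After adding its union $U=a\cup a^2$ we find a new group $\{Ub,(Ub)^2\}$, whose union is $\{1,2,3,4\}\times\{1,3\}$. This relation is not in $\gen{a,b,U}$, because every element there either preserves or swaps the sets $\{1,2\}$ and $\{3,4\}$.
\end{exm}

In Section~\ref{sec:rel} we show that $n$ rounds suffice on $n$ points. The reason is that the union of a nontrivial group has fewer strongly connected components than the identity of the group. Counting components of idempotents to limit the nesting of an operation is a known device. It is used for the stabilization of distance automata in work of Leung, Simon and Kirsten (see \cite{Ki}), and for probabilistic automata in \cite{FGKO}. Jecker \cite{Je} proved a related bound on chains of regular $\mathcal D$-classes of relations.

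Sections~\ref{sec:finite} to~\ref{sec:omega} contain the proofs of Theorems~\ref{thm:fo} and~\ref{thm:more}. Theorem~\ref{thm:ltl} is proved in Section~\ref{sec:ltl}. Its lower bound checks a computation with one small automaton per position, as in \cite[Corollary~2.4]{BKMS}, but with exponentially many positions. These automata are arranged in a cycle of prime length, as in \cite{CH}.

We write $[n]:=\{1,\dots,n\}$, and $\gen A$ is the semigroup generated by $A$. A \emph{subgroup} of a semigroup is any subsemigroup that is a group. Languages of finite words are subsets of $\Sigma^+$ for a finite alphabet $\Sigma$, since the empty word can be treated separately. For a homomorphism $\eta$ defined on $\Sigma^+$, an \emph{$\eta$-class} is a nonempty set of the form $\eta^{-1}(x)$.

\section{Semigroups of relations}\label{sec:rel}

Let $B_n$ be the monoid of binary relations on $[n]$, composed from left to right. It has $2^{n^2}$ elements, and composition distributes over unions. We call $U$ a \emph{factor} of $R$ if $R=XUY$ for some $X,Y\in B_n$.

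Fix a variety of finite groups $\HH$. For a finite group $G$ let $K_\HH(G)$ be the least normal subgroup whose quotient is in $\HH$. If the elements of $G$ are sets, for instance relations, put
\[ \kappa(G):=\bigcup_{g\in K_\HH(G)} g. \]
For the trivial variety $\HH=\triv$ this is the union of all elements of $G$.

\begin{dfn}
For $A\subseteq B_n$ let $\gen A_\HH$ be the least subsemigroup of $B_n$ that contains $A$ and contains $\kappa(G)$ for each of its subgroups $G$.
\end{dfn}

We will decide membership in $\gen A_\HH$ in polynomial space. First we need some facts about idempotents. An idempotent $E\in B_n$ is a transitive relation, and
\begin{equation}\label{eq:loop}
\text{if } (i,j)\in E, \text{ then } (i,k),(k,k),(k,j)\in E \text{ for some } k.
\end{equation}
Indeed $E=E^{n+2}$, and a path with $n+2$ edges repeats an inner vertex.

\begin{dfn}
Let $E\in B_n$ be idempotent. On the set $\{i\mid (i,i)\in E\}$ call $i$ and $j$ equivalent if $(i,j),(j,i)\in E$. The equivalence classes are the \emph{components} of $E$. Their number is the \emph{rank} $\rk E\in\{0,\dots,n\}$.
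\end{dfn}

The following monotonicity is well known (cf.~\cite{FGKO,Ki}).

\begin{lma}\label{lma:mono}
If $E,F\in B_n$ are idempotent and $E$ is a factor of $F$, then $\rk F\le\rk E$.
\end{lma}

\begin{proof}
Let $F=XEY$, and choose a point $i$ from each component of $F$. Since $(i,i)\in XEY$, by \eqref{eq:loop} there is $k_i$ with
\[ (i,k_i)\in XE,\qquad (k_i,k_i)\in E,\qquad (k_i,i)\in EY. \]
Suppose $k_i$ and $k_j$ lie in the same component of $E$. Then $(i,j)$ and $(j,i)$ are in $XE\cdot E\cdot EY=F$, and so $i=j$. Hence the components of $F$ inject into those of $E$.
\end{proof}

\begin{lma}\label{lma:drop}
Let $G$ be a nontrivial subgroup of $B_n$ with identity $E$. Then $U:=\bigcup_{g\in G}g$ is idempotent and $\rk U<\rk E$.
\end{lma}

\begin{proof}
We have $U^2=\bigcup_{g,h\in G}gh=U$ and $E\subseteq U$. If $(i,i)\in g$ for some $g\in G$, then $(i,i)\in g^{|G|}=E$. So $U$ and $E$ have the same loops, and each component of $U$ is a union of components of $E$. Suppose that $\rk U<\rk E$ fails. Then $U$ and $E$ have the same components. We claim that
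\begin{equation}\label{eq:Eg}
E\subseteq g\quad\text{for all } g\in G.
\end{equation}
Let $h$ be the inverse of $g$ in $G$, and let $(k,k)\in E=gh$. There is $l$ with $(k,l)\in g$ and $(l,k)\in h$. Then $k$ and $l$ lie in one component of $U$, hence in one component of $E$. Thus $(l,k)\in E$ and $(k,k)\in gE=g$. So $g$ contains all loops of $E$. Now \eqref{eq:loop} yields $E\subseteq EgE=g$, which proves \eqref{eq:Eg}.

Applying \eqref{eq:Eg} to $h$ gives $g=gE\subseteq gh=E$. Hence $g=E$ for all $g\in G$, a contradiction.
\end{proof}

Next we bound the number of rounds. We state this for general chains, since a second chain will occur in Section~\ref{sec:mod}.

\begin{lma}\label{lma:depth}
Let $S_0\subseteq S_1\subseteq\cdots$ be subsemigroups of $B_n$ such that for all $j\ge0$:
\begin{enumerate}
\item\label{it:a} $\kappa(G)\in S_{j+1}$ for every subgroup $G$ of $S_j$;
\item\label{it:b} every $R\in S_{j+1}\setminus S_j$ has a factor $\kappa(G)\notin S_j$, where $G$ is a subgroup of $S_j$.
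\end{enumerate}
Then $S_{n+1}=S_n$.
\end{lma}

\begin{proof}
We show by induction on $j$ that
\begin{equation}\label{eq:depth}
\text{every } R\in S_{j+1}\setminus S_j \text{ has an idempotent factor of rank less than } n-j.
\end{equation}
Given $R$, choose $G$ as in \eqref{it:b}, and let $E$ be its identity. Since $\kappa(G)\notin S_j$, the group $K_\HH(G)$ is nontrivial. By Lemma~\ref{lma:drop} the factor $\kappa(G)$ is idempotent and has smaller rank than $E$. It remains to show $\rk E\le n-j$.

This is clear for $j=0$. Let $j>0$. By \eqref{it:a} and $\kappa(G)\notin S_j$, some $g\in G$ lies in $S_j\setminus S_{j-1}$. By induction $g$ has an idempotent factor of rank at most $n-j$. This is also a factor of $E=g^{|G|}$. So $\rk E\le n-j$ by Lemma~\ref{lma:mono}, and \eqref{eq:depth} is proved.

Ranks are nonnegative. Hence \eqref{eq:depth} for $j=n$ gives the result.
\end{proof}

Recall that reachability in a graph whose vertices are strings of $s$ bits can be decided in space $O(s^2)$, plus the space for one edge test \cite{Sa}. Recall also that a group of order at most $2^s$, where $s\geq 1$, is generated by $s$ elements. In particular every subgroup of $B_n$ has the form $\gen{g_1,\dots,g_{n^2}}$.

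\begin{lma}\label{lma:kernel}
Let $\HH$ be easy. Given $g_1,\dots,g_{n^2}\in B_n$, one can decide in polynomial space whether $G:=\gen{g_1,\dots,g_{n^2}}$ is a group and, if so, compute $\kappa(G)$.
\end{lma}

\begin{proof}
Membership in $G$ is a reachability question on $B_n$, so it takes space $O(n^4)$. Hence we can run through the elements of $G$ and test the group axioms.

Assume $G$ is a group. We run through its subgroups $N$, each given by $n^2$ generators, and test them for normality. For normal $N$ represent each coset by its lexicographically least element, and number the cosets in the order of their representatives. The multiplication table of $G/N$ has $2^{O(n^2)}$ bits, and each of them can be computed in polynomial space. Run the membership test for $\HH$ on this table, recomputing a bit whenever it is read. Since $\HH$ is easy, this takes space polynomial in $n$.

Now $g\in K_\HH(G)$ iff $g\in N$ for all normal $N$ with $G/N\in\HH$. We obtain $\kappa(G)$ by accumulating the union of these $g$.
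\end{proof}

For $A\subseteq B_n$ define
\begin{equation}\label{eq:chain}
A_0:=A,\quad S_j:=\gen{A_j},\quad A_{j+1}:=A\cup\{\kappa(G)\mid G\text{ is a subgroup of }S_j\}.
\end{equation}
The sets $A_j$ may be exponentially large. Algorithm~\ref{alg:prod} tests membership in them without storing them.

\begin{algorithm}[ht]
\caption{Function $\textbf{PROD}(j,t,R)$ for a given set $A\subseteq B_n$.}
\label{alg:prod}
\begin{algorithmic}[1]
\Input $0\le j\le n$, $0\le t\le n^2$, $R\in B_n$.
\Output Is $R$ a product of at least one and at most $2^t$ elements of $A_j$?
\If{$t>0$}
  \State \textbf{if} $\textbf{PROD}(j,t-1,R)$ \textbf{then return} true
  \For{$X,Y\in B_n$ with $XY=R$}
    \State \textbf{if} $\textbf{PROD}(j,t-1,X)$ and $\textbf{PROD}(j,t-1,Y)$ \textbf{then return} true
  \EndFor
\ElsIf{$R\in A$}\label{l:A}
  \State \Return true
\ElsIf{$j>0$}
  \For{$g_1,\dots,g_{n^2}\in B_n$ that generate a group $G$ with $\kappa(G)=R$}\label{l:G}
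    \State \textbf{if} $\textbf{PROD}(j-1,n^2,g_i)$ for all $i\in[n^2]$ \textbf{then return} true\label{l:rec}
  \EndFor
\EndIf
\State \Return false
\end{algorithmic}
\end{algorithm}

\begin{thm}\label{thm:closure}
Let $\HH$ be easy. Given $A\subseteq B_n$ and $R\in B_n$, the call $\textbf{\upshape PROD}(n,n^2,R)$ decides in polynomial space whether $R\in\gen A_\HH$.
\end{thm}

\begin{proof}
\emph{Correctness of Algorithm~\ref{alg:prod}}.
By induction the sets in \eqref{eq:chain} increase with $j$ and are contained in $\gen A_\HH$. Condition \eqref{it:a} of Lemma~\ref{lma:depth} holds by definition. An element of $S_{j+1}\setminus S_j$ is a product of elements of $A_{j+1}$, not all of which lie in $S_j$. Since $A\subseteq S_j$, condition \eqref{it:b} holds as well. Thus $S_{n+1}=S_n$, and therefore
\begin{equation}\label{eq:Sn}
\gen A_\HH=S_n.
\end{equation}

We verify the stated output by induction on $(j,t)$ in lexicographic order. For $t>0$ the algorithm splits a product into two halves. For $t=0$ it has to decide whether $R\in A_j$. The prefixes of a shortest product with a given value have distinct values. So every element of $S_{j-1}$ is a product of at most $2^{n^2}$ elements of $A_{j-1}$. Hence line~\ref{l:rec} tests whether $G\subseteq S_{j-1}$. Line~\ref{l:G} runs through all subgroups $G$ of $B_n$ with $\kappa(G)=R$. So the output is correct, and by \eqref{eq:Sn} the initial call decides whether $R\in\gen A_\HH$.

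\emph{Complexity of Algorithm~\ref{alg:prod}}.
At any time at most $(n+1)n^2$ calls with $t>0$ are active, and each stores $O(n^2)$ bits. At most $n+1$ calls with $t=0$ are active, and each stores $O(n^4)$ bits. So the stack takes space $O(n^5)$. The tests in lines~\ref{l:A} and~\ref{l:G} make no recursive calls. They take polynomial space by Lemma~\ref{lma:kernel}.
\end{proof}

\section{Finite words}\label{sec:finite}

In this section we reduce separation to Theorem~\ref{thm:closure}. We begin with the known description of pointlike sets.

\begin{dfn}
Let $T$ be a finite semigroup and $\rho\colon\Sigma^+\to T$ a surjective homomorphism. A nonempty set $X\subseteq T$ is \emph{$\Hbar$-pointlike} if for every homomorphism $\eta$ from $\Sigma^+$ to a member of $\Hbar$ there is an $\eta$-class $C$ with $X\subseteq\rho(C)$. For $\HH=\triv$ we say \emph{aperiodic pointlike}.
\end{dfn}

This is equivalent to the usual definition by relational morphisms and does not depend on $\rho$. The nonempty subsets of $T$ form a semigroup under elementwise multiplication.

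\begin{thm}[Henckell \cite{He} for $\HH=\triv$; van Gool and Steinberg \cite{GS}]\label{thm:HGS}
The $\Hbar$-pointlike subsets of a finite semigroup $T$ form the least family $P$ of nonempty subsets of $T$ that contains the singletons, is closed under products and nonempty subsets, and contains $\kappa(G)$ for every subgroup $G$ of $P$.
\end{thm}

If $T\subseteq B_n$, a single subset of $T$ may be too large to store. We show that it is enough to remember its union. For a homomorphism $\rho\colon\Sigma^+\to B_n$ and $C\subseteq\Sigma^+$ put
\[ \rho[C]:=\bigcup_{w\in C}\rho(w)\in B_n. \]

\begin{lma}\label{lma:transfer}
Let $\rho\colon\Sigma^+\to B_n$ be a homomorphism and $S:=\gen{\rho(\Sigma)}_\HH$.
\begin{enumerate}
\item\label{it:sound} For every $R\in S$ and every homomorphism $\eta$ from $\Sigma^+$ to a member of $\Hbar$, there is an $\eta$-class $C$ with $R\subseteq\rho[C]$.
\item\label{it:complete} There is a homomorphism $\eta$ from $\Sigma^+$ to a member of $\Hbar$ such that for every $\eta$-class $C$ some $R\in S$ contains $\rho[C]$.
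\end{enumerate}
\end{lma}

\begin{proof}
We use two standard facts. If a homomorphism maps a finite semigroup onto a group, then it maps some subgroup onto that group. If $f\colon G'\to G$ is a surjective homomorphism of finite groups, then $f(K_\HH(G'))=K_\HH(G)$.

Let $T:=\rho(\Sigma^+)$, and let $P$ be the semigroup of its $\Hbar$-pointlike subsets. For $X\subseteq T$ let $u(X)\in B_n$ be the union of the relations in $X$. Then $u(XY)=u(X)u(Y)$.

\eqref{it:sound}: The semigroup $u(P)$ contains $\rho(\Sigma)$. Each of its subgroups $G$ is the image of a subgroup $G'$ of $P$, and $\kappa(G)=u(\kappa(G'))\in u(P)$ by Theorem~\ref{thm:HGS}. Hence $S\subseteq u(P)$. Write $R=u(X)$ with $X\in P$, and choose an $\eta$-class $C$ with $X\subseteq\rho(C)$. Then $R\subseteq\rho[C]$.

\eqref{it:complete}: Let $P'$ consist of the nonempty $X\subseteq T$ such that $u(X)\subseteq R$ for some $R\in S$. We claim that
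\begin{equation}\label{eq:PP}
P\subseteq P'.
\end{equation}
The family $P'$ contains the singletons and is closed under products and nonempty subsets. Let $G$ be a subgroup of $P'$. The semigroup
\[ \{(X,R)\in G\times S\mid u(X)\subseteq R\} \]
projects onto $G$, and so does one of its subgroups $G'$. Let $G''\subseteq S$ be the second projection of $G'$. Each $X\in K_\HH(G)$ occurs in a pair $(X,R)\in K_\HH(G')$, and then $R\in K_\HH(G'')$. Hence $u(\kappa(G))\subseteq\kappa(G'')\in S$, that is, $\kappa(G)\in P'$. Now \eqref{eq:PP} follows from Theorem~\ref{thm:HGS}.

For each nonempty $X\subseteq T$ outside $P$ choose a homomorphism $\eta_X$ witnessing that $X$ is not pointlike. Let $\eta$ be the product of these finitely many homomorphisms. An $\eta$-class $C$ is contained in an $\eta_X$-class for each such $X$, so $\rho(C)\ne X$. Thus $\rho(C)\in P$, and \eqref{eq:PP} completes the proof.
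\end{proof}

Call languages $L_1,\dots,L_k$ \emph{$\Hbar$-separable} if there are languages $K_s\supseteq L_s$ in $\Hbar$ with $K_1\cap\dots\cap K_k=\emptyset$. For $k=2$ this is the notion from the introduction. Suppose $L_s$ is given by an automaton with initial states $I_s$ and final states $F_s$. Let $[n]$ be the disjoint union of the state sets. Let $\rho(w)\in B_n$ consist of the pairs $(p,q)$ such that some run on $w$ leads from $p$ to $q$.

\begin{lma}\label{lma:crit}
$L_1,\dots,L_k$ are not $\Hbar$-separable iff some $R\in\gen{\rho(\Sigma)}_\HH$ meets $I_s\times F_s$ for all $s\in[k]$.
\end{lma}

\begin{proof}
Note that a language $C$ meets $L_s$ iff $\rho[C]$ meets $I_s\times F_s$.

Assume $R$ exists, and let $K_s\supseteq L_s$ be in $\Hbar$. A single homomorphism $\eta$ to a member of $\Hbar$ recognizes all $K_s$. By Lemma~\ref{lma:transfer}\eqref{it:sound} some $\eta$-class meets every $L_s$. This class is contained in every $K_s$, so the intersection is nonempty.

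Conversely assume the languages are not separable. Take $\eta$ from Lemma~\ref{lma:transfer}\eqref{it:complete}, and let $K_s$ be the union of the $\eta$-classes that meet $L_s$. Since the $K_s$ intersect, some class $C$ meets every $L_s$. Any $R\in\gen{\rho(\Sigma)}_\HH$ containing $\rho[C]$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:more}\eqref{it:H}]
We run through all $R\in B_n$ and test the condition of Lemma~\ref{lma:crit} using Theorem~\ref{thm:closure}. This decides $\Hbar$-separability in polynomial space, even if $k$ is part of the input.

Now let $T$ be given by its table and $X=\{x_1,\dots,x_k\}\subseteq T$. Over the alphabet $T$, let $L_s$ be the set of words with product $x_s$. It has an automaton with $|T|+1$ states. By definition $X$ is $\Hbar$-pointlike iff for every $\eta$ some $\eta$-class meets all $L_s$. This holds iff $L_1,\dots,L_k$ are not $\Hbar$-separable.
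\end{proof}

\begin{clr}\label{clr:fo}
$\sep(\FO)$ and $\sep(\FOq)$ are \pspace-complete.
\end{clr}

\begin{proof}
These logics define the languages in $\Hbar$, where $\HH$ is the variety of trivial or of solvable groups, respectively \cite{St}. The first variety is clearly easy. A group of order $N$ is solvable iff no nontrivial subgroup is generated by its own commutators. Subgroups can be enumerated by lists of at most $\log_2N$ generators, and membership in a generated subgroup is a reachability question. So solvability can be tested in space $O(\log^2N)$. Theorem~\ref{thm:more}\eqref{it:H} gives both upper bounds.

For either logic, deciding whether the language of a deterministic automaton is definable is \pspace-hard \cite{CH,KRSZ}. This is the special case of separating a language from its complement.
\end{proof}

The other varieties named in the introduction are easy because they are described by commutativity, by commutativity of elements of coprime order, and by the order of the group.

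For multiplication tables we adapt the tagging method of \cite{PZ2}. We include the argument in order to obtain a single pair of elements.

\begin{proof}[Proof of Theorem~\ref{thm:more}\eqref{it:pl}]
Only hardness remains. Take a complete deterministic automaton with states $\Z_n$, initial state $0$ and transitions $q\mapsto qa$ that accepts a nonempty language $L\subseteq\Sigma^+$. Add letters $t,\vdash,\dashv$. On the set $\Z_n^2\cup\{\iota,f_0,f_1\}$ let the letters act as the partial maps
\begin{align*}
{\vdash}&\colon \iota\mapsto(0,0), & a&\colon(q,q)\mapsto(qa,0)\quad\text{for } a\in\Sigma,\\
t&\colon(q,k)\mapsto(q,k+1), & {\dashv}&\colon(q,0)\mapsto f_{b(q)},
\end{align*}
where $b(q)=1$ if $q$ is final and $b(q)=0$ otherwise. Let $T$ be the semigroup they generate.

The words $t^j$ and $t^jat^k$ yield at most $n+n^2|\Sigma|$ maps. Every other word over $\Sigma\cup\{t\}$ begins with some $t^jat^ka'$, where $a,a'\in\Sigma$. Its map is either empty or constant on a domain determined by $a$ and by $j,k$ modulo $n$. A nonempty map that involves $\vdash$ has domain $\{\iota\}$. Every remaining nonempty map is $\dashv$, possibly preceded by one of the maps already counted. So $T$ has polynomial size, and its table can be computed in polynomial time.

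Let $s_b:=\{(\iota,f_b)\}\in T$ for $b=0,1$. The words with value $s_0$ or $s_1$ are
\begin{equation}\label{eq:tag}
{\vdash}\,t^{k_1}a_1\cdots t^{k_\ell}a_\ell\,t^{k_{\ell+1}}\,{\dashv},
\end{equation}
where, modulo $n$, we have $k_{\ell+1}=0$ and $k_j$ is the state reached on $a_1\cdots a_{j-1}$ for $j\le\ell$. The value is $s_1$ iff $a_1\cdots a_\ell\in L$.

If $L$ is \FO-definable, then so is the set of words whose letters from $\Sigma$ spell a word in $L$. Hence $\{s_0,s_1\}$ is not aperiodic pointlike. Conversely, let $\eta$ witness that this pair is not aperiodic pointlike. Choose $k$ with $\eta(t^k)=\eta(t^{k+1})$. All exponents in \eqref{eq:tag} can be taken to be at least $k$. So the homomorphism $a\mapsto\eta(t^ka)$ on $\Sigma^+$ never identifies a word in $L$ with a word outside $L$. Thus $L$ is \FO-definable. Hardness now follows from \cite{CH}, since \pspace{} is closed under complement.
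\end{proof}

\section{Modular predicates}\label{sec:mod}

A separator in $\FOp$ may use arbitrary moduli. We show that all sufficiently divisible moduli give the same answer, and that this answer can be found without writing such a modulus down.

Keep the notation $n,\rho,I_s,F_s$ from Lemma~\ref{lma:crit}, with $k=2$ and $\HH=\triv$. Put $N:=2^{n^2}$, and let $d$ be a positive multiple of $N!$.

\begin{dfn}
For $W\subseteq B_n$, a \emph{$W$-product} is a finite sequence whose entries are letters from $\Sigma$ or elements of $W$. Its \emph{weight} is the number of entries that are letters. Its \emph{value} is the product of its entries in $B_n$, where a letter $a$ stands for $\rho(a)$. Let $Z(W)$ be the semigroup of values of nonempty $W$-products whose weight is divisible by $d$.
\end{dfn}

\begin{lma}\label{lma:pump}
We have $R\in Z(W)$ iff $R\in\gen W$ or there are $\ell\in[N]$ and $W$-products $x,y,z$ such that
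\begin{enumerate}
\item $y$ has weight $\ell$, and $x$ and $xy$ have the same value;
\item $xz$ has value $R$ and weight divisible by $\ell$.
\end{enumerate}
In particular $Z(W)$ does not depend on $d$.
\end{lma}

\begin{proof}
The nonempty products of weight $0$ yield $\gen W$. Given $x,y,z$, all products $xy^kz$ have value $R$, and for some $k\ge1$ the weight is divisible by $d$.

Conversely, consider a product with value $R$ whose weight is a positive multiple of $d$. It has prefixes of each of the weights $0,\dots,N$. Two of these, say $x$ and $xy$, have the same value. The weight $\ell\in[N]$ of $y$ divides $d$. Take for $z$ the whole part of the product that follows $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:more}\eqref{it:mod}]
By Corollary~\ref{clr:fo} only $\FOp$ remains. Hardness again follows from that of definability \cite{KRSZ}. For the upper bound define
\[ W_0:=\emptyset,\qquad Z_j:=Z(W_j),\qquad W_{j+1}:=\{\kappa(G)\mid G\text{ is a subgroup of }Z_j\}. \]
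These sets increase with $j$, and $W_{j+1}\subseteq Z_{j+1}$. Consider a nonempty $W_{j+1}$-product of weight divisible by $d$. If all its entries from $W_{j+1}$ lie in $Z_j$, we can replace them by $W_j$-products of weight divisible by $d$. So its value is in $Z_j$. Hence Lemma~\ref{lma:depth} applies and yields $Z_{n+1}=Z_n$. We claim that $L_1,L_2$ are not $\FOp$-separable iff
\begin{equation}\label{eq:modcrit}
\text{the value of some nonempty $W_n$-product meets } I_1\times F_1 \text{ and } I_2\times F_2.
\end{equation}

Let $L_s^{(d)}\subseteq(\Sigma\times\Z_d)^+$ arise from $L_s$ by labelling the positions of each word with $0,1,2,\dots$ modulo $d$. By translating atomic formulas, $L_1,L_2$ are separated by a sentence whose moduli divide $d$ iff $L_1^{(d)},L_2^{(d)}$ are \FO-separable. For $R\in B_n$ and $i,i'\in\Z_d$ put
\[ R_{i,i'}:=\{((p,i),(q,i'))\mid(p,q)\in R\}. \]
On the states $[n]\times\Z_d$ let the letter $(a,i)$ act as $\rho(a)_{i,i+1}$. With initial states $I_s\times\{0\}$ and final states $F_s\times\Z_d$, this automaton accepts $L_s^{(d)}$. Let $S$ be the closure $\gen{\,\cdot\,}_\triv$ of these letter relations. We show that
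\begin{equation}\label{eq:blocks}
S\cup\{\emptyset\}=\{\emptyset\}\cup
\left\{R_{i,i+k}\;\middle|\;
\begin{array}{l} i\in\Z_d,\ R\text{ is the value of a nonempty}\\ \text{$W_n$-product of weight }k\end{array}\right\}.
\end{equation}

For ``$\supseteq$'' it suffices to prove $U_{i,i}\in S$ for all $U\in W_j$ and all $i$. Suppose this holds for $j$. Then $R\mapsto R_{i,i}$ embeds $Z_j$ into $S$. This map preserves unions, so the statement holds for $j+1$.

For ``$\subseteq$'' note that the right side is a semigroup containing the letter relations. Each of its subgroups other than $\{\emptyset\}$ has the form $\{g_{i,i}\mid g\in G\}$ for a single $i$ and a subgroup $G$ of $Z_n$. The union of this subgroup is $\kappa(G)_{i,i}$. It lies in the right side because $\kappa(G)\in Z_{n+1}=Z_n$. This proves \eqref{eq:blocks}.

By \eqref{eq:blocks} and Lemma~\ref{lma:crit}, the languages $L_1^{(d)},L_2^{(d)}$ are not \FO-separable iff \eqref{eq:modcrit} holds. By Lemma~\ref{lma:pump} this condition does not depend on $d$. The moduli in any sentence divide some multiple of $N!$, so the claim follows.

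It remains to test \eqref{eq:modcrit}. To decide $R\in Z_j$ by Lemma~\ref{lma:pump}, run through $\ell$, the value of $x$, and the weight of $x$ modulo $\ell$. What is left are reachability questions on $B_n$, $B_n\times\Z_\ell$ and $B_n\times\{0,\dots,\ell\}$. An edge either multiplies by some $\rho(a)$ and increases the counter, or multiplies by an element of $W_j$. So membership in $Z_j$ takes polynomial space plus the space for one membership test in $W_j$. Likewise, by enumerating generators and using Lemma~\ref{lma:kernel}, membership in $W_{j+1}$ takes polynomial space plus the space for one test in $Z_j$. The polynomials do not depend on $j$, and there are $n$ levels. Hence membership in $W_n$ takes polynomial space. Finally \eqref{eq:modcrit} is one more reachability question on $B_n$.
\end{proof}

\section{Infinite words}\label{sec:omega}

Following \cite{PZ1}, we treat an infinite word as a finite prefix followed by infinitely many factors from one class. We use these classical facts (see \cite{DG,PP}).

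\begin{lma}\label{lma:omega}\leavevmode
\begin{enumerate}
\item\label{it:o1} For every \FO-definable $K\subseteq\Sigma^\omega$ there is a homomorphism $\eta$ from $\Sigma^+$ to a finite aperiodic semigroup such that, for all $\eta$-classes $C,D$, the set $CD^\omega$ is contained in $K$ or disjoint from $K$.
\item\label{it:o2} Let $\eta$ be a homomorphism from $\Sigma^+$ to a finite aperiodic semigroup. The sets $CD^\omega$, where $C,D$ are $\eta$-classes with $DD\subseteq D$, are \FO-definable and cover $\Sigma^\omega$.
\end{enumerate}
\end{lma}

Let $L_1,L_2\subseteq\Sigma^\omega$ be given by B\"uchi automata with initial states $I_1,I_2$. Let $Q$ be the disjoint union of their state sets. For $a\in\Sigma$ define a relation $\rho(a)$ on $Q\times\{0,1\}$. It consists of the pairs $((p,b),(q,c))$ such that there is an $a$-transition from $p$ to $q$, and $c=1$ iff $b=1$ or $q$ is final. Extend $\rho$ to a homomorphism on $\Sigma^+$.

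A pair $(R,R')$ of relations on $Q\times\{0,1\}$ is \emph{$s$-accepting} if there are states $q_0\in I_s,q_1,q_2,\dots$ and bits $c_0,c_1,\dots$, infinitely many of them $1$, such that
\[ ((q_0,0),(q_1,c_0))\in R\quad\text{and}\quad((q_j,0),(q_{j+1},c_j))\in R'\ \text{ for all } j\ge1. \]
This property persists when $R,R'$ are enlarged. It can be tested in polynomial time by searching for a reachable cycle that uses a bit $1$. Cutting and concatenating runs shows for all $C,D\subseteq\Sigma^+$ that
\begin{equation}\label{eq:acc}
CD^\omega\text{ meets }L_s\quad\text{iff}\quad(\rho[C],\rho[D])\text{ is $s$-accepting.}
\end{equation}

\begin{lma}\label{lma:buchi}
$L_1,L_2$ are not \FO-separable iff there are $R,R'\in\gen{\rho(\Sigma)}_\triv$ such that $(R,R')$ is both $1$-accepting and $2$-accepting.
\end{lma}

\begin{proof}
Assume $R,R'$ exist, and let $K\supseteq L_1$ be \FO-definable. Take $\eta$ from Lemma~\ref{lma:omega}\eqref{it:o1}. By Lemma~\ref{lma:transfer}\eqref{it:sound} there are $\eta$-classes $C,D$ with $R\subseteq\rho[C]$ and $R'\subseteq\rho[D]$. By \eqref{eq:acc} the set $CD^\omega$ meets $L_1$ and $L_2$. So it is contained in $K$, and $K$ meets $L_2$.

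Conversely assume the languages are not separable. Take $\eta$ from Lemma~\ref{lma:transfer}\eqref{it:complete}. The union of those sets in Lemma~\ref{lma:omega}\eqref{it:o2} that meet $L_1$ is \FO-definable and contains $L_1$. So one of them, say $CD^\omega$, also meets $L_2$. Choose $R\supseteq\rho[C]$ and $R'\supseteq\rho[D]$ in $\gen{\rho(\Sigma)}_\triv$ and apply \eqref{eq:acc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fo}]
Finite words were treated in Corollary~\ref{clr:fo}. For infinite words, the condition in Lemma~\ref{lma:buchi} can be tested in polynomial space by Theorem~\ref{thm:closure}.

For hardness let $L_1,L_2\subseteq\Sigma^+$, and let $\#$ be a new letter. Then
\begin{equation}\label{eq:pad}
L_1,L_2\text{ are \FO-separable}\quad\text{iff}\quad L_1\#^\omega,L_2\#^\omega\text{ are \FO-separable.}
\end{equation}
Indeed a separator $K$ on the left gives the separator $K\#^\omega$. A separator $K'$ on the right gives $\{w\in\Sigma^+\mid w\#^\omega\in K'\}$, which is recognized by an aperiodic semigroup by Lemma~\ref{lma:omega}\eqref{it:o1}.
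\end{proof}

\section{Linear temporal logic}\label{sec:ltl}

LTL formulas are built from propositional variables and truth constants by Boolean connectives and the operators $\mathsf X$ (next) and $\mathsf U$ (until). As usual $\mathsf G$ means ``always''. We use non-strict until, and $\mathsf X\varphi$ is false at the last position of a finite word. A formula with variables in $\sigma$ defines the set of words over $2^\sigma$ at whose first position it holds. By Kamp's theorem these are exactly the \FO-definable languages, both for finite and for infinite words (see \cite{DG}).

We begin with the upper bound.

\begin{lma}\label{lma:ltlup}
LTL interpolant existence is in \expspace, over finite and over infinite words.
\end{lma}

\begin{proof}
We use the reduction from \cite{KWZ}. Let $\sigma$ be the set of variables common to $\varphi$ and $\psi$. Let $L_1$ and $L_2$ be the projections to $2^\sigma$ of the languages of $\varphi$ and $\neg\psi$. A formula over $\sigma$ is an interpolant iff its language contains $L_1$ and is disjoint from $L_2$. So an interpolant exists iff $L_1,L_2$ are \FO-separable.

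Nondeterministic finite or B\"uchi automata for $\varphi$ and $\neg\psi$ can be built in exponential time \cite{DV,VW}. Projection only relabels their transitions. Now apply Theorem~\ref{thm:fo}.
\end{proof}

For the lower bound suppose that some letters of $\Sigma$ are designated as \emph{end letters}. A \emph{block} is a word that has an end letter at its last position and nowhere else. The next lemma is a form of the cyclic construction in \cite{CH}.

\begin{lma}\label{lma:cycle}
Let $p$ be prime, and let $K_0,\dots,K_{p-1}$ be \FO-definable sets of blocks. For $r\in\{0,1\}$ put
\[ M_r:=\{w_0\cdots w_\ell\mid \ell\equiv r \pmod p,\ w_j\in K_{j\bmod p}\text{ for all }j\}. \]
If $K_0\cap\dots\cap K_{p-1}\neq\emptyset$, then $M_0,M_1$ are not \FO-separable. Otherwise $M_0$ is \FO-definable.
\end{lma}

\begin{proof}
A regular language $K$ is \FO-definable iff for some $k$, and then for all larger $k$,
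\begin{equation}\label{eq:ap}
xu^ky\in K\iff xu^{k+1}y\in K\qquad\text{for all } x,y\in\Sigma^*,\ u\in\Sigma^+.
\end{equation}
If $w$ lies in all $K_i$, then $w^{kp+1}\in M_0$ and $w^{kp+2}\in M_1$ for all $k$. So there is no first-order separator.

Assume the intersection is empty. Choose $k>p$ such that \eqref{eq:ap} holds for all $K_i$. We verify \eqref{eq:ap} for the regular language $M_0$.

Case 1: $u$ contains no end letter. If one of the two words is a product of blocks, then so is the other. The two factorizations differ in only one block, which is $x'u^ky'$ in one and $x'u^{k+1}y'$ in the other. These blocks lie in the same sets $K_i$.

Case 2: $u=u_1u_2$, where the last letter of $u_1$ is an end letter. Then $xu_1$ is a product of blocks, and $v:=u_2u_1$ is a product of $b\ge1$ blocks. The two words are
\[ (xu_1)v^{k-1}(u_2y)\quad\text{and}\quad(xu_1)v^{k}(u_2y). \]
If $p$ divides $b$, then all copies of $v$ start at the same block number modulo $p$. Since $k-1\geq 1$, one more copy does not affect membership in $M_0$. If $p$ does not divide $b$, then the first $p$ copies of $v$ start at all block numbers modulo $p$. Membership of either word in $M_0$ would put the first block of $v$ into every $K_i$. So neither word is in $M_0$.
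\end{proof}

\begin{lma}\label{lma:ltllow}
LTL interpolant existence is \expspace-hard, over finite and over infinite words, even for valid implications $\varphi\to\psi$.
\end{lma}

\begin{proof}
We reduce from the complement of the following \expspace-complete problem (see \cite{EB}).
\dproblem{EXPONENTIAL CORRIDOR TILING}{$m\ge1$ in unary, a finite set $D$ of tiles, relations $D_h,D_v\subseteq D^2$, tiles $\tau_0,\tau_1$}{Is there an array over $D$ with $2^m$ columns and finitely many rows, with first entry $\tau_0$ and last entry $\tau_1$, in which horizontally adjacent pairs are in $D_h$ and vertically adjacent pairs are in $D_v$?}

First consider finite words. The set $\sigma$ of common variables consists of one variable per tile, a variable $e$, $m$ bits for a column number $\mathsf c$, and $m+1$ bits for a modulus $\mathsf p$. The end letters are those in which $e$ holds.

Let $\Pi$ be the set of primes $p$ with $2^m<p<2^{m+1}$. It is nonempty by Bertrand's postulate. For $p\in\Pi$ and $0\le i<p$ let $K_{p,i}$ be the set of blocks with the following properties:
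\begin{itemize}
\item every position carries exactly one tile and has $\mathsf p=p$;
\item $\mathsf c$ starts at $0$, increases by $1$ modulo $2^m$ in each step, and ends at $2^m-1$, so that the block lists an array row by row;
\item this array begins with $\tau_0$, ends with $\tau_1$, and respects $D_h$;
\item if $i<2^m$, then column $i$ respects $D_v$.
\end{itemize}
Each $K_{p,i}$ is \FO-definable. For every $p\in\Pi$ we have
\begin{equation}\label{eq:tile}
\bigcap_{i<p}K_{p,i}\neq\emptyset\quad\text{iff}\quad\text{a tiling exists.}
\end{equation}
Let $M_{p,0},M_{p,1}$ be the corresponding languages from Lemma~\ref{lma:cycle}, and put $L_r:=\bigcup_{p\in\Pi}M_{p,r}$ for $r=0,1$. A word determines its modulus and its number of blocks, so $L_0\cap L_1=\emptyset$. If a tiling exists, then $L_0,L_1$ are not \FO-separable by \eqref{eq:tile} and Lemma~\ref{lma:cycle}. Otherwise $L_0$ is a finite union of \FO-definable languages and is itself a separator.

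Next we construct in polynomial time a formula $\varphi_r$ whose language projects onto $L_r$. Its additional variables are $m+1$ bits for a block number $\mathsf i$ and a tuple $\mathsf z$. Primality is in NP \cite{Pr}. So the Cook--Levin construction gives, in time polynomial in $m$, a propositional formula $\pi(\mathsf p,\mathsf z)$ that can be satisfied by a choice of $\mathsf z$ iff $\mathsf p\in\Pi$. In particular the reduction does not have to find a prime. Let $\varphi_r$ be the conjunction of the following conditions.
\begin{enumerate}
\item At the first position $\mathsf c=\mathsf i=0$, the tile is $\tau_0$, and $\pi(\mathsf p,\mathsf z)$ holds.
\item Every position carries exactly one tile. Where $e$ holds, this tile is $\tau_1$ and $\mathsf c=2^m-1$.
\item From one position to the next, $\mathsf p$ is unchanged and $\mathsf c$ increases by $1$ modulo $2^m$. If $\mathsf c\ne2^m-1$ at the earlier position, then the two tiles form a pair in $D_h$.
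\item From a position without $e$ to the next, $\mathsf i$ is unchanged. From a position with $e$ to the next, $\mathsf i$ increases by $1$ modulo $\mathsf p$, and the new tile is $\tau_0$.
\item At the last position $e$ holds and $\mathsf i=r$.
\item For all $(\tau,\tau')\in D^2\setminus D_v$,
\[ \mathsf G\,\neg\Bigl(\mathsf c=\mathsf i\wedge\tau\wedge\neg e\wedge\mathsf X\bigl((\mathsf c\ne\mathsf i\wedge\neg e)\ \mathsf U\ (\mathsf c=\mathsf i\wedge\tau')\bigr)\Bigr). \]
\end{enumerate}
Equality and successor of binary numbers have propositional formulas of polynomial size. So (1)--(5) can be written in polynomial size using $\mathsf G$ and $\mathsf X$. They say that the word is a product of blocks $w_0\cdots w_\ell$ with a constant modulus $p\in\Pi$, that $\mathsf i=j\bmod p$ throughout $w_j$, that $\ell\equiv r\pmod p$, and that each block has the first three properties listed above. Condition (6) forbids $\tau,\tau'$ as consecutive entries of column $\mathsf i$ within one block. This is the fourth property. Hence the projection of $\varphi_r$ to $\sigma$ is $L_r$.

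Use disjoint copies of $\mathsf i,\mathsf z$ in $\varphi_0$ and $\varphi_1$. Then $\varphi_0\to\neg\varphi_1$ is valid because $L_0\cap L_1=\emptyset$. It has an interpolant iff $L_0,L_1$ are \FO-separable, that is, iff there is no tiling.

For infinite words add a common variable that is required to hold exactly on a nonempty finite prefix. Relativize $\varphi_0,\varphi_1$ to this prefix, and require all common variables to be false after it. The projections become $L_0\#^\omega$ and $L_1\#^\omega$, where $\#$ is the letter in which all variables are false. By \eqref{eq:pad} the answer is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ltl}]
Combine Lemmas~\ref{lma:ltlup} and~\ref{lma:ltllow}.
\end{proof}

\section{Conclusion}

For relations on $n$ points, the closure that describes pointlike sets is reached after $n$ rounds, and each round is a semigroup membership problem. As a result, first-order separation of regular languages has the same complexity as first-order definability: both are \pspace-complete. For LTL the situation is different. Interpolant existence is \expspace-complete and hence strictly harder than validity, which is in \pspace. We end with two questions.

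If $\HH$ consists of all finite groups, then $\sep(\Hbar)$ only asks whether two automata accept disjoint languages. For trivial and for solvable groups the problem is \pspace-complete.

\begin{prm}
Is $\sep(\Hbar)$ \pspace-hard for every proper variety of finite groups $\HH$?
\end{prm}

Our algorithms decide whether a separator or an interpolant exists, but they do not construct one.

\begin{prm}
How large can the smallest LTL interpolant of $\varphi$ and $\psi$ be, when there is one?
\end{prm}

\end{document}
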